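\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\spe}{sp}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
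\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\tT}{\widetilde{\Theta}}

\title{The Hitchin Connection as a Unit-Root Crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that quantum representations of mapping class groups are the monodromy of non-abelian theta functions in positive characteristic too. For $\SL(r)$ at level $k$, and every prime $p\equiv\pm1\pmod{k+r}$ not dividing $2r$, the $p$-adic quantum representation factors through the \'etale fundamental group of the moduli stack of curves in characteristic $p$, and the Hitchin connection is the connection of the associated unit-root crystal. The congruence is necessary. Outside a finite set of primes that does not depend on the genus, the comparison is integral: modulo $p$, the projective bundle of theta functions is trivialised by a finite \'etale cover, and its monodromy is the reduction of the quantum representation.
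\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Over the complex numbers, the non-abelian theta functions of rank $r$ and level $k$ form a vector bundle on the moduli stack $\cM_g$ of curves, with a projectively flat connection due to Hitchin \cite{Hi}. By theorems of Laszlo \cite{La} and Andersen--Ueno \cite{AU2}, its monodromy is the quantum representation of the mapping class group. This representation is defined by skein theory over a cyclotomic field, so it can be completed at a prime $p$, or reduced modulo $p$.

The geometric side can also be reduced: Baier, Bolognesi, Martens and Pauly \cite{BBMP} constructed the Hitchin connection in characteristic $p$. But parallel transport is lost there, and with it the link between the two sides. The purpose of this paper is to restore that link, with the \'etale fundamental group in the place of the mapping class group.

Fix $r,k\geq2$ and put $\ell=k+r$. Let $p\nmid 2r\ell$ be a prime, $\Bbbk=\overline{\mathbb{F}}_p$, and let $\rho_g$ be the $p$-adic completion of the projective quantum representation in genus $g\geq3$. We prove the following.
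\begin{enumerate}[(1)]
\item The representation $\rho_g$ factors through $\pi_1(\cM_{g}\otimes\Bbbk)$ if and only if $p\equiv\pm1\pmod\ell$ (Theorem \ref{descent} and Proposition \ref{converse}).
\item For every such prime, the Hitchin connection over $W(\Bbbk)[1/p]$ is the connection of the unit-root crystal attached to $\rho_g$ (Theorem \ref{comparison}). Both the factorisation and this comparison hold for all conformal blocks of $\SL(r)$, with any genus and any weights.
\item If moreover $p$ exceeds a bound depending only on $r$ and $k$, the crystal is, projectively, the bundle of integral theta functions itself (Theorem \ref{integral}). Modulo $p$, this projective bundle and the connection of \cite{BBMP} therefore become trivial on a finite \'etale Galois cover of $\cM_g\otimes\Bbbk$, and the Galois group acts by the reduction of $\rho_g$ (Corollary \ref{modular}).
\end{enumerate}

The main difficulty is that the image of $\rho_g$ is in general infinite \cite{Ma} and virtually pro-$p$. Grothendieck's specialisation theorem, which concerns covers of degree prime to $p$, does not apply. Our method is to add many marked points and to move one of them at a time on a totally degenerate curve. There the monodromy is assembled from four-point blocks, which we reduce to hypergeometric equations of rank two. It follows that the kernel of specialisation commutes with the motion of each point. Since these motions act irreducibly, the kernel acts by scalars. The same argument, with semistability in place of good reduction, identifies the lattice of integral theta functions.

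\subsection{}
We comment on related work. Godfard showed that the flat bundles of any modular functor carry Hodge structures \cite{Go1} and are defined over number fields \cite{Go2}. We use his formulation of modular functors on proper stacks, and his idea of applying a correspondence to a whole modular functor at once. Esnault and Groechenig \cite{EG} construct Frobenius structures on rigid connections at almost all primes, and Godfard \cite{Go3} proves rigidity results for $r=2$ and $\ell$ prime. That route discards an unspecified set of primes for each genus. Oh \cite{Oh} constructs arithmetic analogues of quantum local systems from configuration spaces, and Griffin \cite{Gr} studies conformal blocks of vertex algebras in positive characteristic. For the $p$-curvature of the Knizhnik--Zamolodchikov connection see \cite{EV}. We are not aware of statements (1)--(3) in the literature.

Several of our tools are borrowed. \'Etale covers were deformed from degenerate curves by Stevenson \cite{St} and Sa\"idi \cite{Sa}. Koberda and Santharoubane \cite{KS} used point-pushing to prove irreducibility of quantum representations. The uniqueness of categories of type $A$ is due to Kazhdan and Wenzl \cite{KW}. The passage from representations to crystals and to vector bundles is that of Katz \cite{Ka} and Lange--Stuhler \cite{LS}.

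\subsection{}
Our motivation comes from two problems raised in \cite[\S1.3]{BBMP}: to study the $p$-curvature of the Hitchin connection, and to find a geometric counterpart of the modular representations of mapping class groups that arise from skein theory. At the primes of (3), the $p$-curvature vanishes in every genus, because the connection is \'etale locally trivial. The modular representations concerned are those at primes that split in $\mathbb{Q}(\cos(2\pi/\ell))$, of the kind used by Masbaum--Reid \cite{MR} and Funar \cite{Fu} to produce large finite quotients of mapping class groups. They turn out to be invariants of the projective bundle of theta functions modulo $p$.

\subsection{}
The paper is organised as follows. Section \ref{recap} summarises what we need about conformal blocks and quantum representations. Section \ref{general} contains general criteria for a local system to descend to characteristic $p$. Section \ref{main} applies them and states the main theorems. The proof of the integral comparison occupies Section \ref{bigproof}. The appendix proves some facts about theta functions in mixed characteristic.

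\subsection{}
We end with the restrictions on $p$. We need $p\nmid 2r\ell$ for the twisted moduli stacks to be smooth Deligne--Mumford stacks; this is also the condition in \cite{BBMP}. In particular we say nothing about the case $p=\ell$ studied by Gilmer and Masbaum \cite{GM}. The congruence $p\equiv\pm1\pmod \ell$ enters only through Proposition \ref{hyper}. Statements (1) and (2) have no further exceptions. The bound in (3) comes from finitely many conditions in genus zero, listed in \S\ref{bound}. We do not compute it, and we do not know whether it is needed.

Throughout, $N=2r\ell$, $p\nmid N$, $W=W(\Bbbk)$ and $K=W[1/p]$. We fix an isomorphism $\Kbar\cong\CC$. It is used both for the base field of our stacks and for the coefficients of representations.

\section{Conformal blocks and quantum representations -- summary of known results}\label{recap}

\subsection{Twisted moduli stacks}\label{stacks}
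Let $\fM_{g,n}$ be the stack obtained from $\Mbar_{g,n}$ by extracting an $N$-th root of each branch of the boundary, of each cotangent line, and of the determinant of the Hodge bundle (see \cite{Ch} and \cite[\S2.2]{Go2}). We regard it over $W$. It is a smooth proper Deligne--Mumford stack with connected fibres, and the gluing, forgetful and permutation maps lift to it.

The fundamental group of $\fM_{g,n}(\CC)$ is a quotient of a central extension of the mapping class group. It is generated by lifts of Dehn twists and by the central element, all of finite order. Its abelianisation is therefore finite.

A forgetful map $\fM_{g,n}\to\fM_{g,n-1}$ is proper and flat, and is locally either smooth or of the form $(x,y)\mapsto xy$. Its fibres are gerbes over twisted curves. They are connected and reduced, with stabilisers of order prime to $p$. We call \emph{cusp} a $W$-point lying over a zero-dimensional boundary stratum. Each normalised component of the fibre over a cusp is parametrised by a gluing map
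\begin{equation}\label{gamma}
\gamma:\fM_{0,4}\times\prod\fM_{0,3}\longrightarrow\fM_{g,n},
\end{equation}
with the forgotten point on the first factor. More precisely, the component and the source of $\gamma$ are \'etale gerbes over the same orbifold line, and both map to $\fM_{g,n}$ through a third such gerbe. Passing between these gerbes affects none of the properties considered below.

\subsection{Modular functors}
A \emph{modular functor} consists of flat bundles, or local systems, on the stacks $\fM_{g,n}$, one for each colouring $\lambda=(\lambda_1,\dots,\lambda_n)$ of the marked points. They come with compatible isomorphisms for the forgetful, permutation and gluing maps. Under a gluing map, each bundle becomes a direct sum, over the colours at the node, of the bundles of the normalised curve. The stabiliser coming from the Hodge bundle acts by a character, the central charge. See \cite[\S2.3]{Go2} for the axioms.

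\begin{theorem}[{\cite{BK,EP,AU1}; see \cite[\S5]{Go1}}]\label{BKthm}
The genus zero part of a modular functor over $\CC$ defines a ribbon fusion category. If two modular functors have the same central charge, an equivalence of their ribbon categories is induced by an isomorphism of modular functors.
\end{theorem}

The fusion rules, the twists, and the eigenvalues of the braiding of a simple object with itself are read off from the zero-dimensional stack $\fM_{0,3}$, with its permutation action.

\subsection{Conformal blocks}\label{blocks}
Our colours are the dominant weights of $\SL(r)$ of level at most $k$. Let $\pi:\Bun\to\Mbar_{g,n}$ be the stack of $\SL(r)$-bundles on the universal curve over $W$. It is smooth with irreducible geometric fibres \cite{BF}. Let $\cL$ be the inverse of the determinant of cohomology, normalised along the trivial bundle. Let $E_x(\mu)$ be the bundle associated, at a point $x$ of the curve, with the dual of the Weyl module of highest weight $\mu$. Put
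\[
\cF=\cL^k\otimes\bigotimes_iE_{x_i}(\lambda_i),\qquad \Theta_g(\lambda)=\pi_*\cF .
\]
Over $K$ this is the vector bundle of conformal blocks, and it commutes with base change \cite[Theorem 1.7]{BF}.

We keep the notation $\Theta_g(\lambda)$ for its pull-back to $\fM_{g,n}$, twisted by the fractional powers of the Hodge and cotangent lines given by the central charge and the conformal weights $h_{\lambda_i}$. We use the following results of Tsuchiya, Ueno and Yamada \cite{TUY}, see also \cite[Chapter 7]{BK}.
\begin{enumerate}[(a)]
\item $\Theta_g(\lambda)_K$ has a flat connection with logarithmic poles on the boundary, the WZW connection.
\item Along a boundary branch $t=0$, the bundle is the direct sum of the conformal blocks of the normalised curve, over the colours $\mu$ at the node. The residue on the summand $\mu$ is the integer $-Nh_\mu$, which is zero for $\mu=0$ and negative otherwise. The induced projective connection on each summand is its WZW connection.
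\item Sewing extends a section $\varphi$ of the summand $\mu$ to a section $t^{Nh_\mu}(\varphi+O(t))$ that is horizontal in the direction $t$. These sections span a vector bundle $\cV_g(\lambda)\subset\Theta_g(\lambda)_K$ on which the connection has no poles. The $\cV_g(\lambda)$ form a modular functor, with gluing given by leading terms.
\end{enumerate}
For $g\geq3$ and $n=0$, the resulting projective connection on $\cM_g$ is Hitchin's \cite{La}.

\subsection{Quantum representations}
Let $q=e^{\pi i/\ell}$ and let $V$ be the vector representation. Blanchet \cite[\S2]{Bl} constructs the modular category $\cC$ of $\SL(r)$ at level $k$ from the Homflypt skein category. One kills the negligible morphisms, and adjoins an isomorphism from the $r$-th exterior power of $V$ to the unit. The only denominators are $q-q^{-1}$ and the quantum integers $[j]$ with $0<j<\ell$. These and the global dimension are units at $p$.

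So $\cC$ is a modular category over the ring of integers $R\subset W$ of a finite unramified extension of $\mathbb{Q}_p$. We take $R$ large enough to contain a square root of the global dimension. The associated topological quantum field theory \cite[Chapter IV]{Tu} is then defined over $R$. It gives a modular functor of free $R$-modules $\Lambda_g(\lambda)$.

\begin{theorem}[Andersen--Ueno \cite{AU2}]\label{AUthm}
The modular functor $\Lambda\otimes_R\CC$ is the monodromy of $\cV_\CC$.
\end{theorem}

As $\GL(\Lambda_g(\lambda))$ is profinite, $\Lambda_g(\lambda)$ is a continuous representation of the \'etale fundamental group of $\fM_{g,n}\otimes\Kbar$. The representation $\rho_g$ of the introduction is the projectivisation of $\Lambda_g$.

We recall three properties of $\cC$ \cite{Bl,We}. Every colour is a direct summand of a power of $V$. The algebra $\End(V^{\otimes m})$ is generated by the braid generators $\sigma_i$, whose two eigenvalues have ratio $-q^2$. Finally, $a\otimes V$ is the sum of the colours obtained by adding one box to the Young diagram $a$. If two such boxes have axial distance $d$, then $0<d<\ell$ and the corresponding twists have ratio $q^{\pm2d}\neq1$.

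\begin{lemma}[Kazhdan--Wenzl \cite{KW}]\label{KWlemma}
Let $\cC'$ be a ribbon fusion category over $\CC$ with the same colours, fusion rules and twists as $\cC_\CC$, and the same braiding eigenvalues on $V\otimes V$. Then there is a ribbon equivalence $\cC_\CC\to\cC'$ preserving the colours.
\end{lemma}

\begin{proof}
We include the argument for this version. The object $V$ of $\cC'$ satisfies the Homflypt relations, so it defines a ribbon functor from the skein category. The kernel of the map from the Hecke algebra to $\End_{\cC'}(V^{\otimes m})$ consists of negligible elements. The image therefore has dimension at least $\dim\End_{\cC_\CC}(V^{\otimes m})=\dim\End_{\cC'}(V^{\otimes m})$. So the map is onto and kills all negligible elements.

Young idempotents of non-zero dimension thus go to simple objects. Since twists separate the summands of $a\otimes V$, induction on the number of boxes shows that each goes to the object of its own colour. In particular the $r$-th exterior power goes to the unit, and the functor extends to $\cC_\CC$. It is bijective on simple objects, hence an equivalence.
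\end{proof}

\section{Local systems and reduction modulo $p$}\label{general}

In this section $\cX$ and $\cY$ are smooth proper Deligne--Mumford stacks over $W$ with connected fibres. The results of \cite[X]{SGA1} extend to them, using Grothendieck's existence theorem for stacks \cite{Ol}.

\subsection{Descent}
There is a surjective specialisation map
\[
\spe:\pi_1(\cX_{\Kbar})\longrightarrow\pi_1(\cX)=\pi_1(\cX_\Bbbk).
\]

\begin{definition}
A continuous representation of $\pi_1(\cX_{\Kbar})$ \emph{descends} if it factors through $\spe$. We use the same word for proper nodal curves over $W$.
\end{definition}

For a $\Bbbk$-point $y$, let $A_y\cong W[[t_1,\dots,t_s]]$ be the completed local ring. We call the connected scheme $T_y=\Spec(A_y\otimes_W\Kbar)$ the \emph{tube} of $y$.

\begin{lemma}\label{tube}
For any $y$, the kernel of $\spe$ is the closed normal subgroup generated by the image of $\pi_1(T_y)$.
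\end{lemma}

\begin{proof}
The image lies in the kernel because $A_y$ is strictly henselian. Conversely, consider a finite \'etale cover of $\cX_{\Kbar}$ that splits over $T_y$. The cover and its splitting are defined over a finite extension of $K$, with ring of integers $W'$. Normalisation commutes with completion, so the normalisation of $\cX_{W'}$ in the cover is \'etale over $y$. It is then \'etale over the generic point of the special fibre, and by purity of the branch locus it is \'etale everywhere.
\end{proof}

Descent is inherited by pull-backs, sums, tensor products and direct summands. Conversely, a representation descends as soon as its pull-back does, under a morphism that is smooth at some point of the special fibre. Indeed the induced map of tubes has a section.

\begin{lemma}\label{scalars}
Suppose that $\pi_1(\cX_{\Kbar})$ has finite abelianisation, and let $\rho$ be a representation on a free $R$-module $\Lambda$. If $\Ker(\spe)$ acts by scalars, then $\rho$ descends.
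\end{lemma}

\begin{proof}
Since $\det\rho$ has finite order, $Z=\rho(\Ker\spe)$ consists of roots of unity in $R$. As $p$ is odd and $R$ is unramified, $Z$ is finite of order prime to $p$. The preimage $\Pi'$ of $Z\times(1+p\End\Lambda)$ is open and contains $\Ker(\spe)$. It corresponds to a finite \'etale cover of $\cX$ with the same specialisation kernel. By Grothendieck's theorem on covers of degree prime to $p$, the character $\Pi'\to Z$ descends. Hence $Z=1$.
\end{proof}

\subsection{Families with a good fibre}
Let $f:\cY\to\cX$ be a proper flat family of nodal stacky curves, with connected fibres and relative stabilisers of order prime to $p$. Let $P$ be the kernel of $\pi_1(\cY_{\Kbar})\to\pi_1(\cX_{\Kbar})$. By the homotopy exact sequence, $P$ is the image of the fundamental group of any geometric fibre over $\Kbar$, singular or not.

\begin{proposition}\label{centralise}
Let $\rho$ be a representation of $\pi_1(\cY_{\Kbar})$ on a free $R$-module. Suppose that its restriction to the fibre $F$ over some $x\in\cX(W)$ descends. Then $\rho(\Ker\spe)$ commutes with $\rho(P)$.
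\end{proposition}

\begin{proof}
Let $A$ and $T$ be the completed local ring and the tube of the reduction of $x$. Choose a $W$-point of $F$, with reduction $y$, and use its geometric generic point as base point. Both $F_{\Kbar}$ and the tube $T_y$ of $y$ in $\cY$ map to $\cY_T$. Let $\Phi$ and $D$ be the images of their fundamental groups in $\pi_1(\cY_T)$. The subgroup $\Phi$ is normal, by the homotopy exact sequence over $T$.

The restriction of $\rho$ to $F$ comes from $\pi_1(F_\Bbbk)$, and $\pi_1(F_\Bbbk)=\pi_1(\cY_A)$ by properness. Composing with $\pi_1(\cY_T)\to\pi_1(\cY_A)$ gives a second representation $\rho'$ of $\pi_1(\cY_T)$. It agrees with $\rho$ on $\Phi$. It is trivial on $D$, because $T_y\to\cY_A$ factors through $\Spec A_y$. For $\delta\in D$ and $h\in\Phi$ we get
\[
\rho(\delta h\delta^{-1})=\rho'(\delta h\delta^{-1})=\rho'(h)=\rho(h).
\]
So $\rho(D)$ centralises $\rho(\Phi)=\rho(P)$. The centraliser of this normal subgroup is closed and normal, and Lemma \ref{tube} concludes the proof.
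\end{proof}

For the forgetful maps of \S\ref{stacks} and a cusp $x$, the hypothesis can be checked on the normalised components of $F$. Indeed the nodes are \'etale over $W$, so the gluing data of a cover extend from $\Kbar$ to the \'etale models on the components.

\subsection{Unit-root crystals}\label{crystals}
Let $\Lambda$ be a representation of $\pi_1(\cX)$ on a free $R$-module. On $\cX\otimes W/p^n$, \'etale descent turns $\Lambda/p^n\otimes_R\cO$ into a vector bundle with the flat connection $1\otimes d$. By the existence theorem, these bundles come from a vector bundle with flat connection $\cE(\Lambda)$ on $\cX$. It underlies the unit-root crystal attached to $\Lambda$ by Katz \cite[Chapter 4]{Ka}, for the power of Frobenius that is trivial on $R$.

The functor $\cE$ commutes with sums, tensor products and pull-backs. On a zero-dimensional stack it is extension of scalars from $R$ to $W$. By construction $\cE(\Lambda)/p^n$, with its connection, is trivial on the finite \'etale cover defined by $\Lambda/p^n$.

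\section{A $p$-adic description of the Hitchin connection}\label{main}

We now verify the criteria of Section \ref{general} for the quantum representations. We write $V^m$ for the colouring of $m$ points by $V$.

\subsection{Blocks of rank two}\label{ranktwo}
The module $\Lambda_0(V,V,a,b)$ has rank at most two. It has rank two when $b^*$ is obtained from $a$ by adding two boxes, and both orders are allowed. Their axial distance then satisfies $2\leq d\leq\ell-2$. Every such $d$ occurs: add boxes in rows $1$ and $v$ to the hook $(u,1^{v-2})$, where $1\leq u<k$ and $2\leq v\leq r$, to get $d=u+v-1$.

Consider the family over $\cM_{0,4}$ of smooth projective curves
\[
y^\ell=(x-z_1)(x-z_2)(x-z_3)^{d-1}(x-z_4)^{\ell-d-1}.
\]
Let $H_j$ be the eigenspace of their first cohomology for the $j$-th power of the tautological character of $\mu_\ell$. For $j$ prime to $\ell$, it is an irreducible local system of rank two \cite{DM}. Its two Hodge numbers are $s_j-1$ and $3-s_j$, where
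\[
s_j=2\Big\langle\frac j\ell\Big\rangle+\Big\langle\frac{j(d-1)}\ell\Big\rangle+\Big\langle\frac{-j(d+1)}\ell\Big\rangle
\]
and $\langle\cdot\rangle$ is the fractional part. In particular $s_1=1$ and $s_{-1}=3$, so each of $H_{1}$ and $H_{-1}$ has a single Hodge type.

\begin{lemma}\label{identify}
The local systems $\Lambda_0(V,V,a,b)\otimes\CC$ and $H_1$ are projectively isomorphic.
\end{lemma}

\begin{proof}
Let $\sigma$ be the half twist exchanging $z_1$ and $z_2$, and $\tau$ the twist about $z_2$ and $z_3$. Both local systems extend to irreducible representations of the group generated by $\sigma$ and $\tau$; for the first, this is the seminormal form of \cite{We}. In both, the eigenvalues of $\sigma$ have ratio $-q^2$ and those of $\tau$ have ratio $q^{2d}$. Since $(\sigma\tau)^2$ is central, $\sigma\tau$ has trace zero. After rescaling the generators to have determinant one, and changing their signs if necessary, the traces of $\sigma$, $\tau$ and $\sigma\tau$ therefore agree. These three traces determine an irreducible representation of rank two.
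\end{proof}

Let $A=W[[t]]$ and $T$ be the completed local ring and the tube of a point of $\cM_{0,4}(\Bbbk)$. As $p\nmid\ell$, the Jacobians of our curves form an abelian scheme over $A$. Its $p$-divisible group splits under $\ZZ_p[\mu_\ell]$. Let $\GG$ be the summand corresponding to the eigenspaces $H_1,H_p,H_{p^2},\dots$.

\begin{proposition}\label{hyper}
If $p\equiv\pm1\pmod\ell$, then $\Lambda_0(V,V,a,b)$ descends for all $a,b$.
\end{proposition}

\begin{proof}
In rank one this is Lemma \ref{scalars}. In rank two, $\GG$ involves only $H_1$ and possibly $H_{-1}$. Its Hodge filtration is therefore a sum of eigenspaces, and has exactly one $\mu_\ell$-stable lift across any square-zero thickening. By Grothendieck--Messing theory \cite{Me}, the closed fibre of $\GG$ has a unique equivariant deformation over each Artinian quotient of $A$. Hence $\GG$ is pulled back from $W$, and $\pi_1(T)$ acts trivially on its Tate module.

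By Lemma \ref{identify}, $\pi_1(T)$ acts on $\Lambda_0(V,V,a,b)$ by scalars. Now apply Lemmas \ref{tube} and \ref{scalars}.
\end{proof}

\subsection{Moving the marked points}
Let $P_i\subset\pi_1(\fM_{g,m}\otimes\Kbar)$ be the kernel of the map that forgets the $i$-th point.

\begin{proposition}\label{irreducible}
Fix $g\geq0$. For every sufficiently large multiple $m$ of $r$, the images of $P_1,\dots,P_m$ generate the $R$-algebra $\End_R\Lambda_g(V^m)$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the closed surface of genus $g$, with the marked points in a disc, and let $\mathcal{A}$ be the algebra generated. The groups $P_i$ contain the point-pushing maps, so $\mathcal{A}$ contains the pure braids of $\Sigma$. As $q^4-1$ is a unit, $\sigma_i$ is a polynomial over $R$ in $\sigma_i^2$. Hence $\mathcal{A}$ contains all braids of $\Sigma$, and with them the algebra $\End(V^{\otimes m})$. Now
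\[
\Lambda_g(V^m)=\bigoplus_c\Lambda_g(c)\otimes\Hom(c,V^{\otimes m}),
\]
where $c$ runs over the colours in the root lattice, and $\End(V^{\otimes m})$ is the product of the endomorphism algebras of the second factors. So it suffices to show that, for large $m$, the module $\Hom_R(\Lambda_g(c),\Lambda_g(c'))$ is spanned by the operators
\begin{equation}\label{plat}
v\circ\beta\circ u,\qquad u:c\to V^{\otimes m},\quad\beta\text{ a braid of }\Sigma,\quad v:V^{\otimes m}\to c'.
\end{equation}

We first note that it is spanned by ribbon graphs in $\Sigma\times[0,1]$. The modules $\Lambda_g(c')$ and $\Lambda_g(c)^*$ are spanned by graphs in handlebodies. So our module is spanned by cobordisms that are disjoint unions of two handlebodies containing graphs. Replacing the disjoint union by a connected sum multiplies the operator by a unit. The connected sum is obtained from $\Sigma\times[0,1]$ by surgery, and the surgery formula writes its operator as an $R$-linear combination of graphs in $\Sigma\times[0,1]$.

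Next we put such a graph in the form \eqref{plat}. Place a coupon at each local extremum of the height, and orient all edges upwards. Every colour is a summand of a power of $V$, so after cabling all edges are coloured by $V$. Since $V^*$ is a summand of $V^{\otimes(r-1)}$, a coupon $V^{\otimes a}\to V^{\otimes b}$ is the composite of a source $1\to V^{\otimes(r-1)a}\otimes V^{\otimes b}$ and a sink $V^{\otimes ra}\to1$. Pull all sources down, and all sinks up, along generic vertical lines, and gather them in the disc. The strands stay monotone, so what lies between is a braid.

Only finitely many graphs are needed. We can raise the number of strands by $r$ by adding a source and a sink whose composite is $1$. So the same $m$ works for all of them.
\end{proof}

\subsection{Descent of the quantum representations}

\begin{theorem}\label{descent}
If $p\equiv\pm1\pmod\ell$, then $\Lambda_g(\lambda)$ descends for all $g$ and $\lambda$.
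\end{theorem}

\begin{proof}
We make two observations about a fixed genus $g$.

First, let $m$ be as in Proposition \ref{irreducible}. Suppose that $\Lambda_g(V^m)$ descends on the fibre over one cusp of $\fM_{g,m-1}$. By Proposition \ref{centralise} and symmetry, the action of $\Ker(\spe)$ commutes with that of every $P_i$. It is therefore scalar, and $\Lambda_g(V^m)$ descends by Lemma \ref{scalars}.

Second, if $\Lambda_g(V^m)$ descends for all large multiples $m$ of $r$, then every $\Lambda_g(\lambda)$ does. We may assume that $n\geq1$, by adding a point of colour $0$, and that $\Lambda_g(\lambda)\neq0$. Choose large $m_i$ such that $\lambda_i$ is a summand of $V^{\otimes m_i}$. Then $r$ divides $m=\sum m_i$. Attach to the $i$-th point a fixed rational curve with $m_i$ marked points. This gives a map $\fM_{g,n}\to\fM_{g,m}$, and $\Lambda_g(\lambda)$ is a direct summand of the pull-back of $\Lambda_g(V^m)$.

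Now take $g=0$, and the cusp given by a chain of rational curves. Every curve in the chain carries a marked point. So on each component of the fibre, $\Lambda_0(V^m)$ is a sum of blocks $\Lambda_0(V,V,a,b)$, tensored with local systems on zero-dimensional stacks. These descend by Proposition \ref{hyper}. By the two observations, all blocks of genus zero descend.

Finally take any $g$ and any cusp. On each component of the fibre we now have a sum of four-point blocks of genus zero, which descend. The two observations finish the proof.
\end{proof}

Over the locus of smooth curves, $\fM_g$ is a gerbe over $\cM_g$ whose band acts by scalars. So $\rho_g$ is a projective representation of $\pi_1(\cM_g\otimes\Bbbk)$.

\begin{proposition}\label{converse}
If $p\not\equiv\pm1\pmod\ell$ and $g\geq3$, then $\rho_g$ does not descend.
\end{proposition}

\begin{proof}
Write $p\equiv\pm j$ with $2\leq j<\ell/2$, and put $d=\lfloor\ell/j\rfloor$. Then $2\leq d\leq\ell-2$ and
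\[
s_j=1+\lfloor j(d+1)/\ell\rfloor-\lfloor j(d-1)/\ell\rfloor=2 .
\]
So $H_p$ has Hodge numbers $(1,1)$. Choose a block of rank two with this $d$. It occurs in the pull-back of $\Lambda_g$ under the map that glues a fixed four-pointed curve of genus $g-3$ to a four-pointed rational curve.

If $\rho_g$ descended, $\pi_1(T)$ would therefore act on $H_1$ by scalars. The determinant of $H_1$ has finite order, so these scalars would be roots of unity of order prime to $p$. They would then be trivial, by Abhyankar's lemma and purity. Thus the Tate module of $\GG$ would be pulled back from $K$, and by Tate's theorem \cite[Theorem 4]{Ta} the group $\GG$ would be pulled back from $W$. The Hodge filtration of $H_p$ would be horizontal, contradicting its irreducibility.
\end{proof}

By purity, good reduction of a cover is decided at the generic point of the special fibre. So it makes no difference in this proposition whether one works on $\fM_g$ or on $\cM_g$.

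\subsection{The associated crystal}

\begin{theorem}\label{comparison}
Let $p\equiv\pm1\pmod\ell$. For all $g$ and $\lambda$ there is an isomorphism of flat bundles on $\fM_{g,n}\otimes K$,
\[
\cE(\Lambda_g(\lambda))_K\cong\cV_g(\lambda).
\]
Over $\Kbar$, these isomorphisms can be chosen to form an isomorphism of modular functors. In particular, for $g\geq 3$, Hitchin's connection over $K$ is the projective connection of the unit-root crystal $\cE(\Lambda_g)$.
\end{theorem}

\begin{proof}
The structural isomorphisms of the modular functor $\Lambda$ relate local systems that descend. Since specialisation is surjective, they are isomorphisms over $W$. Applying $\cE$ and extending scalars to $\Kbar=\CC$ gives a modular functor $\cE(\Lambda)_\CC$.

On zero-dimensional stacks $\cE$ is extension of scalars. So $\cE(\Lambda)_\CC$ has the same central charge, fusion rules, twists and braiding eigenvalues on $V\otimes V$ as $\Lambda\otimes\CC$. By Lemma \ref{KWlemma} its ribbon category is $\cC_\CC$. By Theorems \ref{BKthm} and \ref{AUthm} it is isomorphic to $\cV_\CC$.

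For fixed $g$ and $\lambda$, the space of horizontal morphisms commutes with extension of the base field. As $K$ is infinite, there is an isomorphism over $K$.
\end{proof}

\subsection{Theta functions modulo $p$}
Theorem \ref{comparison} gives two lattices in the same bundle: the crystal, and the integral theta functions. The next result says that they agree.

\begin{theorem}\label{integral}
There is a number $p_0$, depending only on $r$ and $k$, with the following property. Let $p>p_0$ satisfy $p\equiv\pm1\pmod\ell$, and let $g\geq3$. Then $\Theta_g=\pi_*\cL^k$ is locally free on $\cM_g\otimes W$, and there is an isomorphism
\[
\PP(\Theta_g)\cong\PP(\cE(\Lambda_g))
\]
over $\cM_g\otimes W$ that carries Hitchin's connection to the connection of the crystal. On a dense open substack of $\cM_g\otimes\Bbbk$, the reduction $\Theta_g/p$ is the sheaf of non-abelian theta functions formed in characteristic $p$.
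\end{theorem}

The proof is given in Section \ref{bigproof}.

\begin{corollary}\label{modular}
For such $p$ and $g$, the projective bundle $\PP(\Theta_g/p)$ is the one associated with the reduction
\[
\overline\rho_g:\pi_1(\cM_g\otimes\Bbbk)\longrightarrow\PGL(\Lambda_g/p)
\]
of the quantum representation, and it determines $\overline\rho_g$ up to conjugacy over $\Bbbk$. The connection of \cite{BBMP} becomes trivial on the finite \'etale cover defined by $\overline\rho_g$. In particular its $p$-curvature is zero.
\end{corollary}

\begin{proof}
The first claim follows from the theorem and \S\ref{crystals}. The Satake compactification of $\cM_g$ has boundary of codimension at least two. So functions on a connected finite \'etale cover of $\cM_g\otimes\Bbbk$ are constant, and so are maps from it to $\PGL$. An isomorphism between the bundles associated with two representations is therefore a conjugation.

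It remains to see that Hitchin's connection reduces to that of \cite[Theorem 4.8.1]{BBMP}. Work on an affine scheme $S$, \'etale over $\cM_g\otimes W$. Let $D$ be a heat operator over $K$, with Hitchin's symbol, lifting an integral vector field on $S$. Its symbol is integral. Let $a\geq0$ be minimal such that $p^aD+f$ is integral for some $f\in\cO(S)[1/p]$. If $a>0$, the reduction of this operator is a vertical operator of order at most one. By \cite[Proposition 4.1.1]{BBMP} it is a function on $S_\Bbbk$, and subtracting a lift of that function contradicts minimality. So the projective heat operator is integral. Its reduction has the symbol prescribed in \cite{BBMP}, and such an operator is unique.
\end{proof}

\section{Proof of Theorem \ref{integral}}\label{bigproof}

\subsection{The bound}\label{bound}
For any $g$ and $\lambda$, let $\tT_g(\lambda)$ be the sheaf on $\fM_{g,n}$ of those sections of $\cV_g(\lambda)$ that lie in $\Theta_g(\lambda)$ at the generic point of the special fibre. We choose $p_0$ so that every $p>p_0$ satisfies the following.
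\begin{enumerate}[(i)]
\item $p>N$, and $p>Nh_\mu$ for every colour $\mu$.
\item For smooth rational curves over $\Bbbk$ with three or four marked points, $H^0(\Bun,\cF)$ has the same dimension as in characteristic zero.
\item Each $\tT_0(a,b,c,d)$ is semistable modulo $p$.
\end{enumerate}
Condition (ii) excludes finitely many primes by Lemma \ref{genuszero}. So does (iii): the finitely many bundles $\cV_0(a,b,c,d)$ are unitary \cite{Be}, hence semistable, and semistability is an open condition. From now on $p>p_0$ and $p\equiv\pm1\pmod\ell$.

By (ii) and Lemma \ref{factorisation}, $H^0(\Bun,\cF)$ has its characteristic zero dimension at every point in the image of a map \eqref{gamma}. By Lemma \ref{free}, $\Theta_g(\lambda)$ is then a coherent reflexive sheaf. It is locally free near these images and commutes with base change at their points. By Lemma \ref{factorisation} again, the decomposition of \S\ref{blocks}(b) holds over $W$ near these points. In particular it holds at the generic point of the special fibre of every boundary divisor.

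\subsection{Removing the poles}

\begin{lemma}\label{shear}
The sheaf $\tT_g(\lambda)$ is locally free wherever $\Theta_g(\lambda)$ is. Moreover:
\begin{enumerate}[(a)]
\item for each map $\gamma$ as in \eqref{gamma}, the bundle $\gamma^*\tT_g(\lambda)$ is semistable of degree zero modulo $p$;
\item at the generic point of the special fibre of a boundary branch $D$, the image of $\tT_g(\lambda)|_D\to\Theta_g(\lambda)|_D$ is the summand $\mu=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We pass from $\cG=\Theta_g(\lambda)$ to $\tT_g(\lambda)$ by elementary modifications. By Lemma \ref{sugawara}, the connection is locally an integral logarithmic connection plus a scalar form. Its residue along a branch $D$ is thus integral up to a scalar. It has integer eigenvalues, so it is integral. By (i), the eigenvalues lie in $(-p,0]$, and distinct ones stay distinct modulo $p$. Hence $\cG|_D$ is the direct sum of its generalised eigenbundles.

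Write $\cG|_D=Q\oplus Q'$, where $Q$ belongs to the lowest eigenvalue. If that eigenvalue is negative, replace $\cG$ by $\cG'=\Ker(\cG\to Q)$. This is a vector bundle on which the projective connection is again integral and logarithmic, and there is an exact sequence
\begin{equation}\label{elementary}
0\longrightarrow Q(-D)\longrightarrow\cG'|_D\longrightarrow Q'\longrightarrow0 .
\end{equation}
The lowest eigenvalue has increased by one, and the eigenvalues along the other branches have not changed. After finitely many steps all eigenvalues vanish. The resulting bundle is $\cV_g(\lambda)$ over $K$, by uniqueness of Deligne's extension, and it is $\Theta_g(\lambda)$ away from the boundary. So it is $\tT_g(\lambda)$.

For (b), note that at each step $\cG'|_D\to\cG|_D$ is onto on the generalised eigenbundles for the eigenvalue $0$.

For (a), first perform the modifications along the branches that contain the image of $\gamma$, in a fixed order. Initially $\gamma^*\cG$ is a direct sum of bundles $\Theta_0(a,b,c,d)\otimes M$, with $M$ a line bundle. Each summand is preserved by the connection, and the residues along these branches act on it by scalars. By \eqref{elementary} and induction, $\gamma^*\cG$ keeps a filtration by subbundles, preserved by the connection, with graded pieces of this kind.

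The remaining modifications take place along the branches transverse to $\gamma$. They commute with $\gamma^*$. They also respect the filtration, since taking a generalised eigenbundle is exact. At the end, each graded piece is a twist of some $\tT_0(a,b,c,d)$ by a line bundle. It has degree zero, since over $K$ it has a connection without poles. Now (a) follows from (iii).
\end{proof}

\begin{lemma}\label{degree}
On the geometric generic fibre of a forgetful map $\fM_{g,n}\otimes\Bbbk\to\fM_{g,n-1}\otimes\Bbbk$, every subsheaf of $\tT_g(\lambda)/p$ has degree at most zero.
\end{lemma}

\begin{proof}
It is enough to consider a subbundle. Choose a discrete valuation ring over $\Bbbk$ that specialises the generic point of the base to a cusp, and over whose fraction field the subbundle is defined. The sheaf $\tT_g(\lambda)$ is locally free along the closed fibre, hence on the whole family of curves. The subbundle is a section of a Grassmann bundle over the generic fibre. The closure of this section is flat, so we may compute the degree of the tautological subbundle on its closed fibre.

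A component of that closed fibre is of one of two kinds. It may be a section over a component of the degenerate curve, and then the degree is at most zero by Lemma \ref{shear}(a). Otherwise it lies in a single Grassmannian, and the degree is negative.
\end{proof}

\subsection{Comparison of the lattices}
Fix $m$ as in Proposition \ref{irreducible}. Write $\Lambda=\Lambda_g(V^m)$ and $\tT=\tT_g(V^m)$.

\begin{proposition}\label{manypoints}
A scalar multiple of the isomorphism of Theorem \ref{comparison} is an isomorphism $\phi:\cE(\Lambda)\to\tT$.
\end{proposition}

\begin{proof}
Scale it by a power of $p$ so that, at the generic point of the special fibre, it is integral and non-zero modulo $p$. Both sheaves are reflexive. So $\phi$ is defined everywhere, and it suffices to prove that the kernel $S$ of $\phi$ modulo $p$ vanishes generically.

Let $Y\to\fM_{g,m}\otimes\Bbbk$ be the connected Galois cover that trivialises $\Lambda/p$, with group $\Gamma\subset\GL(\Lambda/p)$. The subsheaf $S$ defines a $\Gamma$-equivariant rational map $s$ from $Y$ to a Grassmannian of $\Lambda\otimes_R\Bbbk$.

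Consider the geometric generic fibre of the map forgetting the $i$-th point, and a connected component $Y'$ of its preimage in $Y$. The quotient $(\cE(\Lambda)/p)/S$ embeds in $\tT/p$. So it has degree at most zero on $Y'$, by Lemma \ref{degree}. It is also a quotient of a trivial bundle. Hence $s$ is constant on $Y'$.

The stabiliser of $Y'$ in $\Gamma$ is the image of the fundamental group of the fibre. By the homotopy exact sequence over $W$, this is the image of $P_i$. By equivariance, the generic value of $s$ is a subspace stable under $P_i$. This holds for every $i$, so by Proposition \ref{irreducible} the subspace is zero or everything. The second case is excluded by the scaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
Restrict $\phi$ along the gluing map $\fM_{g,1}\times\fM_{0,m+1}\to\fM_{g,m}$, and work at the generic point of the special fibre of the source. Project to the summand with colour $0$ at the node. By Lemma \ref{shear}(b), the image of $\tT$ is $\Theta_g(0)\boxtimes\Theta_0(0,V^m)$, up to a scalar. The gluing isomorphisms of $\Lambda$ are defined over $R$, so the image of $\cE(\Lambda)$ is $\cE(\Lambda_g(0))\boxtimes\cE(\Lambda_0(0,V^m))$.

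The flat bundle $\cV_g(V^m)$ is absolutely irreducible, by Proposition \ref{irreducible}. So $\phi$ is a scalar multiple of the map given by the isomorphism of modular functors in Theorem \ref{comparison}. It is therefore compatible with the two projections. The map it induces on their targets is a tensor product $\phi_g\boxtimes\phi_0$ of horizontal isomorphisms, with $\phi_g$ pulled back from $\fM_g$. The product is defined over $K$, so we can take both factors to be defined over $K$.

We have shown that $\phi_g\boxtimes\phi_0$ identifies the two product lattices, up to a scalar. The elementary divisors of a tensor product are the products of those of its factors, so all elementary divisors of $\phi_g$ are equal. After scaling, $\phi_g:\cE(\Lambda_g)\to\tT_g$ is an isomorphism at the generic point of the special fibre, and hence everywhere by reflexivity.

Over smooth curves $\tT_g=\Theta_g$, and the connection is Hitchin's by \cite{La}. The last assertion of the theorem follows from the last assertion of Lemma \ref{free}, applied at a cusp.
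\end{proof}

\appendix
\section{Basic facts about theta functions over $W$}

\subsection{Local freeness and factorisation}
We keep the notation of \S\ref{blocks}, write $\Theta=\Theta_g(\lambda)$, and let $e$ be the rank of $\Theta_K$.

\begin{lemma}\label{free}
Let $y\in\Mbar_{g,n}(\Bbbk)$ be a point with $\dim H^0(\Bun_y,\cF)=e$. Then $\Theta$ is coherent and reflexive, and it is free at $y$ with fibre $H^0(\Bun_y,\cF)$. The map $\Theta/p\to\pi_*(\cF/p)$ is an isomorphism at $y$.
\end{lemma}

\begin{proof}
Put $A=A_y$. The functor $M\mapsto H^0(\Bun_A,\cF\otimes M)$ on $A$-modules of finite length is left exact, and its value on $\Bbbk$ has dimension $e$. By Matlis duality it is $\Hom_A(Q,-)$, for an $A$-module $Q$ with $e$ generators.

Let $A\to W'$ be a point with values in a finite extension of $W$. The sections of $\cF$ on $\Bun_{W'}$ form a module of rank $e$. By Krull's intersection theorem they inject into the formal sections, that is, into $\Hom_A(Q,W')$. So all relations among the generators of $Q$ vanish at this point. These points are dense, hence $Q$ is free.

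The natural map $\Theta\otimes A\to Q^*$ is bijective after inverting $p$, since we have just seen that it is injective on the fibre at each maximal ideal of $A[1/p]$. Modulo $p$ it factors as
\[
(\Theta/p)\otimes A\longrightarrow\pi_*(\cF/p)\otimes A\longrightarrow Q^*/p .
\]
The first map is injective. So is the second, by Krull's theorem on a quasi-compact open substack of the integral stack $\Bun_{A/p}$. It follows that $\Theta\otimes A=Q^*$ and that both maps are bijective. This proves the statements at $y$.

Finally, $\Bun$ is smooth with irreducible special fibre. So a section of $\Theta_K$ lies in $\Theta$ as soon as it does at the generic point of the special fibre. The stalk there is free, and $\Theta$ is therefore coherent and reflexive.
\end{proof}

Let $\widetilde C$ be the normalisation of a curve $C$ at a node. Then $\Bun(C)\to\Bun(\widetilde C)$ is a fibration with fibre $\SL(r)$, compatible with $\cL$. Matrix coefficients define, over any base, a map
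\begin{equation}\label{fact}
\bigoplus_\mu H^0\big(\Bun(\widetilde C),\cF\otimes E_{x'}(\mu)\otimes E_{x''}(\mu^*)\big)\longrightarrow H^0(\Bun(C),\cF),
\end{equation}
provided $p>\ell$. Here $\mu$ runs over the colours and $x',x''$ lie over the node. In characteristic zero this is the decomposition of \S\ref{blocks}(b).

\begin{lemma}\label{factorisation}
If $p>\ell$, then \eqref{fact} is an isomorphism for every nodal curve over $\Bbbk$.
\end{lemma}

\begin{proof}
The coordinate ring of $\SL(r)$ has a bimodule filtration with one graded piece for each dominant weight $\mu$, the tensor product of the dual Weyl modules for $\mu$ and $\mu^*$ \cite[II.4.20]{Ja}. The colours form a lower set for the dominance order, so we can let them come first. They lie in the lowest $p$-alcove, so their Weyl modules are simple and their contribution is a direct sum.

It remains to see that a weight $\mu$ of level greater than $k$ contributes no sections. Such a section lives on the stack of bundles with a flag at $x'$. That stack is covered by the rational curves of Hecke modifications at $x'$ attached to the affine simple root. On these curves the bundle is a sum of line bundles of degree $k$ minus the level of $\mu$, which is negative.
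\end{proof}

\begin{lemma}\label{genuszero}
Fix $n$ and $\lambda$, and let $g=0$. For all but finitely many $p$, we have $\dim H^0(\Bun_y,\cF)=e$ for all $y\in\cM_{0,n}(\Bbbk)$.
\end{lemma}

\begin{proof}
On $\PP^1$ the trivial bundle is an open point of $\Bun$, over which the sections of $\cF$ are the invariants of a tensor product of dual Weyl modules. Its complement is an irreducible divisor, with generic point $\cO(1)\oplus\cO^{r-2}\oplus\cO(-1)$. An invariant extends if and only if it has no pole along the versal deformation of that bundle, which has one parameter and is defined over $\ZZ$.

So, after inverting an integer, $H^0(\Bun_y,\cF)$ is the kernel at $y$ of a map of vector bundles on $\cM_{0,n}$. This map has constant rank in characteristic zero. It therefore has constant rank after inverting finitely many more primes.
\end{proof}

\subsection{The connection}

\begin{lemma}\label{sugawara}
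Where $\Theta$ is locally free, the projective WZW connection is integral, with logarithmic poles along the boundary.
\end{lemma}

\begin{proof}
Projective logarithmic connections form a torsor under a vector bundle. So it suffices to work at the generic point of the special fibre. We may assume $n\geq1$, and we choose formal coordinates at the marked points.

The product of the affine Grassmannians at these points maps onto $\Bun$, over $W$ \cite{Fa}. A theta function is therefore integral if and only if its pull-back is. Up to a scalar, the derivative along an integral vector field acts on the pull-back by that vector field plus Sugawara operators, attached to integral vector fields on the punctured discs. These operators are $1/2\ell$ times quadratic expressions in the loop algebra, formed with dual bases for the trace form. The trace form is perfect over $W$ and $2\ell$ is a unit, so they preserve integral sections.
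\end{proof}

\begin{thebibliography}{BBMP}

\bibitem[AU1]{AU1} J.~E. Andersen and K. Ueno, \emph{Modular functors are determined by their genus zero data}, Quantum Topol. 3 (2012).

\bibitem[AU2]{AU2} J.~E. Andersen and K. Ueno, \emph{Construction of the Witten--Reshetikhin--Turaev TQFT from conformal field theory}, Invent. Math. 201 (2015).

\bibitem[BBMP]{BBMP} T. Baier, M. Bolognesi, J. Martens and C. Pauly, \emph{The Hitchin connection in arbitrary characteristic}, arXiv:2002.12288.

\bibitem[BK]{BK} B. Bakalov and A. Kirillov, Jr., \emph{Lectures on tensor categories and modular functors}, Amer. Math. Soc., 2001.

\bibitem[Be]{Be} P. Belkale, \emph{Unitarity of the KZ/Hitchin connection on conformal blocks in genus 0 for arbitrary Lie algebras}, J. Math. Pures Appl. 98 (2012).

\bibitem[BF]{BF} P. Belkale and N. Fakhruddin, \emph{Triviality properties of principal bundles on singular curves}, arXiv:1509.06425.

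\bibitem[Bl]{Bl} C. Blanchet, \emph{Hecke algebras, modular categories and 3-manifolds quantum invariants}, Topology 39 (2000).

\bibitem[Ch]{Ch} A. Chiodo, \emph{Stable twisted curves and their $r$-spin structures}, Ann. Inst. Fourier 58 (2008).

\bibitem[DM]{DM} P. Deligne and G.~D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

\bibitem[EG]{EG} H. Esnault and M. Groechenig, \emph{Rigid connections and $F$-isocrystals}, Acta Math. 225 (2020).

\bibitem[EP]{EP} P. Etingof and D. Penneys, \emph{Rigidity of non-negligible objects of moderate growth in semisimple braided categories}, preprint, 2024.

\bibitem[EV]{EV} P. Etingof and A. Varchenko, \emph{$p$-curvature of periodic pencils of flat connections}, arXiv:2401.05652.

\bibitem[Fa]{Fa} G. Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. 5 (2003).

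\bibitem[Fu]{Fu} L. Funar, \emph{Zariski density and finite quotients of mapping class groups}, arXiv:1106.4165.

\bibitem[GM]{GM} P. Gilmer and G. Masbaum, \emph{Integral lattices in TQFT}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem[Go1]{Go1} P. Godfard, \emph{Hodge structures on conformal blocks}, arXiv:2406.07459.

\bibitem[Go2]{Go2} P. Godfard, \emph{Conformal blocks are quasi-geometric}, arXiv:2509.18393.

\bibitem[Go3]{Go3} P. Godfard, \emph{Rigidity of $\mathrm{SU}(2)$ and $\mathrm{SO}(3)$ quantum representations of mapping class groups at prime levels}, arXiv:2511.19795.

\bibitem[Gr]{Gr} C. Griffin, \emph{Conformal blocks for modular vertex algebras}, arXiv:2609.38376.

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Hi]{Hi} N. Hitchin, \emph{Flat connections and geometric quantization}, Comm. Math. Phys. 131 (1990).

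\bibitem[Ja]{Ja} J.~C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Ka]{Ka} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in Lecture Notes in Math. 350, Springer, 1973.

\bibitem[KW]{KW} D. Kazhdan and H. Wenzl, \emph{Reconstructing monoidal categories}, Adv. Soviet Math. 16, Part 2 (1993).

\bibitem[KS]{KS} T. Koberda and R. Santharoubane, \emph{Irreducibility of quantum representations of mapping class groups with boundary}, Quantum Topol. 9 (2018).

\bibitem[LS]{LS} H. Lange and U. Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. 156 (1977).

\bibitem[La]{La} Y. Laszlo, \emph{Hitchin's and WZW connections are the same}, J. Differential Geom. 49 (1998).

\bibitem[Ma]{Ma} G. Masbaum, \emph{An element of infinite order in TQFT-representations of mapping class groups}, Contemp. Math. 233 (1999).

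\bibitem[MR]{MR} G. Masbaum and A. Reid, \emph{All finite groups are involved in the mapping class group}, Geom. Topol. 16 (2012).

\bibitem[Me]{Me} W. Messing, \emph{The crystals associated to Barsotti--Tate groups}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[Oh]{Oh} G. Oh, \emph{Arithmetic quantum local systems over the moduli of curves}, arXiv:2501.09377.

\bibitem[Ol]{Ol} M. Olsson, \emph{On proper coverings of Artin stacks}, Adv. Math. 198 (2005).

\bibitem[Sa]{Sa} M. Sa\"idi, \emph{Rev\^etements mod\'er\'es et groupe fondamental de graphe de groupes}, Compositio Math. 107 (1997).

\bibitem[St]{St} K. Stevenson, \emph{Galois groups of unramified covers of projective curves in characteristic $p$}, J. Algebra 182 (1996).

\bibitem[Ta]{Ta} J. Tate, \emph{$p$-divisible groups}, in Proceedings of a Conference on Local Fields, Springer, 1967.

\bibitem[TUY]{TUY} A. Tsuchiya, K. Ueno and Y. Yamada, \emph{Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math. 19 (1989).

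\bibitem[Tu]{Tu} V. Turaev, \emph{Quantum invariants of knots and 3-manifolds}, de Gruyter, 1994.

\bibitem[We]{We} H. Wenzl, \emph{Hecke algebras of type $A_n$ and subfactors}, Invent. Math. 92 (1988).

\end{thebibliography}

\end{document}
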